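\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\mf}{\mathfrak}
\newcommand{\cu}{\subseteq}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[From proper to cocompact actions]{From proper to cocompact actions of hyperbolic groups on median spaces and cube complexes}
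\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for uniformly locally finite cube complexes, cocompactness in Agol's theorem can be replaced by acylindricity. If a hyperbolic group $G$ acts properly on such a ${\rm CAT}(0)$ cube complex, then $G$ is cocompactly cubulated, unless arbitrarily distant pairs of hyperplanes are stabilised by non-abelian free subgroups. Orbits may be distorted and hyperplane stabilisers may be infinitely generated. The proof applies to median spaces of any rank. In particular, every word hyperbolic discrete subgroup of ${\rm Isom}(\HH^n)$ acts properly and coboundedly on a median space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper gives a procedure that turns proper actions of hyperbolic groups on median spaces into proper, cobounded ones. When the input is a ${\rm CAT}(0)$ cube complex, so is the output.

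Recall that a metric space $X$ is \emph{median} if any three points $a,b,c$ admit exactly one point $m(a,b,c)$ lying metrically between each two of them. Real trees, $L^1$ spaces and vertex sets of ${\rm CAT}(0)$ cube complexes are examples. Every median space carries a canonical measure on its set of walls \cite{CDH}, and much of the halfspace geometry of cube complexes survives in this setting \cite{Fio}.

A recurring question in \cite{CDH,Fio,CD} is how far an action on a median space can be improved. The two ends of the scale are far apart. A proper action on a median space amounts to the Haagerup property \cite{CDH}. By contrast, a hyperbolic group acting properly and cocompactly on a ${\rm CAT}(0)$ cube complex is virtually compact special by Agol's theorem \cite{Agol}; it is then linear and its quasiconvex subgroups are separable.

The standard route to cocompactness passes through quasiconvexity. Sageev proved that finitely many quasiconvex codimension-one subgroups of a hyperbolic group give a cocompact action on their dual cube complex \cite{Sageev}; see \cite{HW} for extensions. Groves and Manning removed properness from Agol's theorem, keeping cocompactness and quasiconvexity \cite{GM}. We keep properness instead, and assume neither of the other two properties.

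\begin{thmintro}\label{A}
Let a hyperbolic group $G$ act properly on a uniformly locally finite ${\rm CAT}(0)$ cube complex $X$. Suppose that, for some $R_0$, no non-abelian free subgroup of $G$ stabilises two hyperplanes separated by $R_0$ or more others. Then $G$ acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex. In particular, $G$ is virtually compact special.
\end{thmintro}

The hypothesis holds whenever the action is \emph{acylindrical on the hyperplanes} in the sense of Genevois \cite{Gen}, i.e.\ when distant hyperplanes have uniformly finite common stabiliser. The complex $X$ need not be hyperbolic, nor admit any cocompact action, and no separability is assumed. Hyperbolicity of $G$ cannot be dropped: Brady's subgroups \cite{Brady} act properly on cocompact hyperbolic cube complexes, but are not of type $F_3$.

Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}. Swarup asked whether the converse holds for finitely presented subgroups; see \cite{Bestvina}. We obtain a converse for the system of hyperplane stabilisers of a proper action.

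\begin{thmintro}\label{B}
Let a hyperbolic group $G$ act properly on a uniformly locally finite ${\rm CAT}(0)$ cube complex, with finitely many orbits of hyperplanes. If all hyperplane stabilisers have finite height, then $G$ is cocompactly cubulated, and each finitely generated subgroup of a hyperplane stabiliser $K$ lies in a subgroup of $K$ that is quasiconvex in $G$.

In particular, the hyperplane stabilisers are all quasiconvex if and only if they are all finitely generated and of finite height.
\end{thmintro}

One can always arrange for finitely many orbits of hyperplanes by passing to the convex hull of a vertex orbit.

Both results come from a construction for median spaces. We call a median space \emph{locally finite} if the walls crossing any given ball have finite measure. We call a proper action \emph{slim} if, roughly, few orbit points lie near parallel copies of any long interval. Precise definitions are in Section~\ref{prelim}; there is no restriction on the rank.

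\begin{thmintro}\label{C}
Let a hyperbolic group $G$ admit a slim action on a locally finite median space $X$. Then $G$ acts properly and coboundedly on a locally finite median space $Y$, and orbit maps $G\to Y$ are quasi-isometries. If $X$ is the vertex set of a ${\rm CAT}(0)$ cube complex, then $G$ acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex with vertex set $Y$.
\end{thmintro}

Chatterji and Dru\c tu showed that $\HH^n$ is at finite distance from a median space \cite{CD}. Uniform lattices in ${\rm Isom}(\HH^n)$ thus act properly and coboundedly on a median space. Theorem~\ref{C} reaches discrete groups that may be geometrically infinite or contain parabolics.

\begin{corintro}\label{D}
Every discrete subgroup of ${\rm Isom}(\HH^n)$ that is hyperbolic as an abstract group acts properly and coboundedly on a median space, with quasi-isometric orbit maps.
\end{corintro}

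The main ingredient is a maximum principle. Consider the distance in $X$ to a convex set, as a function on $G$. A connected set seen from a far away point of $G$ under a definite angle is reached by exponentially many geodesics. Slimness ensures that, along one of them, the function increases linearly. Hence it cannot have a large maximum on the hull of a connected set. We use this to cut the trace on $G$ of each wall of $X$ into uniformly quasiconvex pieces, which become the walls of $Y$. The cutting is modelled on Dunwoody's tracks \cite{Dunwoody}, although tracks themselves need not be quasiconvex and have to be grouped. The final coboundedness argument is a version of those in \cite{Sageev,CD}.

We do not settle whether the assumption on free subgroups can be removed from Theorem~\ref{A}. The height assumption is needed in Theorem~\ref{B}. Indeed, a closed fibred hyperbolic $3$-manifold group acts on the product of a cocompact cubulation with a line, and the fibre subgroup stabilises hyperplanes. We also do not prove that $Y$ is locally compact, or of finite rank when $X$ is, except in the cubical case. In particular, Theorem~\ref{C} does not produce cube complexes from non-discrete median spaces.

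{\bf Structure of the paper.} Section~\ref{prelim} collects background, defines slim actions and gives two criteria for slimness. Section~\ref{max} proves the maximum principle and the quasiconvexity of pieces. In Section~\ref{new} we construct $Y$, prove Theorem~\ref{C} and deduce the other results.

\section{Preliminaries.}\label{prelim}

\subsection{Median spaces.}

We refer to \cite{CDH} and Section~2 of \cite{Fio} for the following facts. Let $X$ be a median space. The median map is $1$-Lipschitz in each variable. The \emph{interval} $I=I(a,b)$ is the set of points between $a$ and $b$; its \emph{length} is $d(a,b)$. The gate-projection $\pi_I(u):=m(a,b,u)$ is a $1$-Lipschitz retraction onto $I$, and it satisfies $d(u,v)=d(u,\pi_I(u))+d(\pi_I(u),v)$ for $v\in I$.

A subset is \emph{convex} if it contains the interval between any two of its points. A \emph{wall} is a partition of $X$ into two nonempty convex \emph{sides}. We write $\W$ for the set of walls and $\W(u|v)$ for those separating $u$ and $v$. By Theorem~5.1 in \cite{CDH}, the $\s$-algebra generated by the sets $\W(u|v)$ carries an isometry-invariant measure $\mu$ with $\mu(\W(u|v))=d(u,v)$. In a cube complex, $\mu$ is the counting measure on hyperplanes.

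For a finite set $F\cu X$, let $\vol(F)$ be the measure of the set of walls that separate two points of $F$. This number only depends on the metric on the finite median subalgebra generated by $F$. Indeed, each wall of that subalgebra is the only one separating some pair of its points, and it contributes their distance to $\vol(F)$.

\begin{defn}
The space $X$ is \emph{locally finite} if, for each ball $B$, the numbers $\vol(F)$ with $F\cu B$ finite are bounded above.
\end{defn}

Local finiteness passes to median subalgebras. It holds for the vertex set of a locally finite cube complex.

\begin{ex}\label{sets}
The finite-measure subsets of a measure space, taken up to null sets, form a median space. The distance is the measure of the symmetric difference, and the median of three sets is given by majority vote. Here $\vol(F)$ is the measure of the set of points lying in some, but not all, members of $F$.
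\end{ex}

A metric space is \emph{$\kappa$-connected} if any two points are joined by a finite chain with steps of length at most $\kappa$.

\begin{lem}\label{steps}
Let $X$ be a median space.
\begin{enumerate}
\item The subalgebra generated by a $\kappa$-connected subset is $\kappa$-connected.
\item If $X$ is $\kappa$-connected and $0\leq\rho<d(a,b)$, there exists $u\in I(a,b)$ with $\rho-\kappa<d(a,u)\leq\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
For part~1, move the three arguments of a median along chains, one at a time. For part~2, project a chain from $a$ to $b$ onto $I(a,b)$ and take its last point within distance $\rho$ of $a$.
\end{proof}

\subsection{Hyperbolic groups.}

From now on, $G$ is a hyperbolic group with a fixed finite presentation. We write $|x-y|$ for the word metric, $|x|:=|x-1|$, and $(x|y)_w$ for the Gromov product. Geodesics are regarded as sequences of vertices. Fix $\delta\geq 1$ such that geodesic triangles are $\delta$-slim and
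\begin{align}
(x|z)_w&\geq\min\{(x|y)_w,(y|z)_w\}-\delta, \label{hyp1}\\
d(w,\gamma)&\leq (x|y)_w+\delta, \label{hyp2}
\end{align}
for all $w,x,y,z\in G$ and all geodesics $\gamma$ from $x$ to $y$. For $F\cu G$, we denote by $\hull(F)$ the union of all geodesics with endpoints in $F$. The set $F$ is \emph{$k$-quasiconvex} if $\hull(F)$ lies in its $k$-neighbourhood.

The next two lemmas are standard; we include proofs to fix constants. The first is Frink's chain inequality, familiar from the construction of visual metrics. Set $c:=\frac{\log 2}{2\delta}$ and $\rho_x(u,v):=e^{-c(u|v)_x}$.

\begin{lem}\label{frink}
For $n\geq 1$ and $x,u_0,...,u_n\in G$, we have
\[\rho_x(u_0,u_n)\leq 2\sum_{i=0}^{n-1}\rho_x(u_i,u_{i+1}).\]
\end{lem}
\begin{proof}
Call the sum $S$ and argue by induction on $n$. Choose $j$ so that the terms with $i<j$ and the terms with $i>j$ each add up to at most $S/2$. The numbers $\rho_x(u_0,u_j)$, $\rho_x(u_j,u_{j+1})$, $\rho_x(u_{j+1},u_n)$ are then at most $S$; we omit the first if $j=0$ and the last if $j=n-1$. Applying \eqref{hyp1} twice gives $\rho_x(u_0,u_n)\leq e^{2c\delta}S=2S$.
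\end{proof}

\begin{lem}\label{helly}
Let $\mathscr{Q}$ be a family of pairwise-intersecting, $k$-quasiconvex subsets of $G$, all meeting a fixed finite set. Then some $g\in G$ lies within $2k+4\delta$ of every member of $\mathscr{Q}$.
\end{lem}
\begin{proof}
Choose $Q_0\in\mathscr{Q}$ maximising $n:=d(1,Q_0)$, and $g\in Q_0$ with $|g|=n$. Given $Q\in\mathscr{Q}$, pick $q\in Q\cap Q_0$ and $q'\in Q$ with $|q'|\leq n$. Geodesics from $g$ to $q$ stay at distance at least $n-k$ from $1$. Thus \eqref{hyp2} gives $(1|q)_g=n-(g|q)_1\leq k+\delta$. By \eqref{hyp1}, one of $(1|q')_g$ and $(q'|q)_g$ is at most $k+2\delta$. In the first case, $|g-q'|\leq 2(1|q')_g\leq 2k+4\delta$. In the second, \eqref{hyp2} and quasiconvexity yield $d(g,Q)\leq 2k+3\delta$.
\end{proof}

\subsection{Slim actions.}

Let $G$ act by isometries on a median space $X$ with basepoint $o$. The action is \emph{proper} if each ball contains $go$ for only finitely many $g\in G$. Balls $B(\cdot,\cdot)$ are closed.

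\begin{defn}\label{slim}
The action is \emph{slim} if it is proper and there are constants $R,C>0$ with the following property. For all $t\geq 2$, all $\tau\geq 0$ and every interval $I\cu X$ of length at most $t$,
\[\#\big\{g\in G \ \big|\ |g|\leq t,\ \diam\pi_I(B(go,\tau))\geq R\big\}\leq t^Ce^{C\tau}.\]
\end{defn}

Translating $I$, we obtain the same bound for $g$ in any ball of radius $t$ in $G$. Slimness passes to invariant subalgebras containing $o$.

\begin{prop}\label{cubes slim}
Under the hypotheses of Theorem~\ref{A}, the action on the vertex set of $X$ is slim.
\end{prop}
\begin{proof}
A subgroup $E\leq G$ with no non-abelian free subgroups is finite or virtually cyclic \cite[Chapter~8]{GH}. Finite subgroups of $G$ have bounded order, and there is $\lambda>0$ with $|u^n|\geq\lambda|n|$ for all infinite-order $u\in G$ and all $n$; see \cite[Chapter~III.$\Gamma$]{BH}. Hence $E$ has a trivial or infinite cyclic subgroup of uniformly bounded index. It follows that each left coset of $E$ meets a ball of radius $t\geq 2$ in at most $C_0t$ points, where $C_0$ only depends on $G$. Right cosets are left cosets of conjugates, so the same holds for them.

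Let $V\geq 2$ bound the valence, and thus the dimension, of $X$. Set $R:=V(R_0+2)$, with $R_0$ an integer. Suppose that $\diam\pi_I(B(go,\tau))\geq R$. Then at least $R$ hyperplanes crossing $I$ separate the same two points of $B(go,\tau)$. By Dilworth's theorem, $R_0+2$ of them form a chain. Its outermost members $\mf{v},\mf{w}$ are separated by $R_0$ hyperplanes, and both are dual to edges in $B(go,\tau)$.

There are at most $t^2$ choices for the pair $(\mf{v},\mf{w})$, as at most $t$ hyperplanes cross $I$. There are at most $V^{2\tau+4}$ choices for $(g^{-1}\mf{v},g^{-1}\mf{w})$. Once both pairs are fixed, $g$ lies in a single coset of the common stabiliser of $\mf{v}$ and $\mf{w}$. So at most $C_0t^3V^{2\tau+4}$ elements are counted in Definition~\ref{slim}.
\end{proof}

\begin{prop}\label{hyp slim}
If $X$ is Gromov hyperbolic and $\#\{g\in G\mid d(o,go)\leq\rho\}$ grows at most exponentially in $\rho$, then the action is slim.
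\end{prop}
\begin{proof}
Let $X$ satisfy the four-point inequality with additive error $2\eta$, and set $R:=\eta+1$. Suppose that $u,v\in B(go,\tau)$ have projections $u',v'\in I$ with $d(u',v')>\eta$. The gate property gives
\[d(u,v')+d(v,u')=d(u,u')+d(v,v')+2d(u',v').\]
By the four-point inequality, this is at most $d(u,v)+d(u',v')+2\eta$. Hence $d(u,u')\leq 2\tau+2\eta$ and $d(go,I)\leq 3\tau+2\eta$.

Write $I=I(a,b)$. If $p,q\in I$ and $|d(a,p)-d(a,q)|\leq 1$, the four-point inequality gives $d(p,q)\leq 2\eta+1$. So $I$ is covered by at most $t+1$ sets of diameter at most $2\eta+1$. The points $go$ under consideration are therefore covered by $t+1$ sets of diameter at most $6\tau+6\eta+1$, and the growth assumption concludes.
\end{proof}

\section{A maximum principle.}\label{max}

Throughout this section, we fix an integer $r\geq 1$ and a slim action of $G$ on a $\kappa$-connected median space $X$, with constants $R,C$. We also fix $L\geq 1$ such that $d(xo,yo)\leq L|x-y|$ for all $x,y\in G$.

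\subsection{Unsplit sets.}

We need a notion of connectedness that interacts well with hulls.

\begin{defn}
A \emph{splitting} of a finite set $F\cu G$ is a partition into two nonempty parts such that $(u|u')_v>r$ whenever $u,u'$ lie in one part and $v$ lies in the other. Here $u=u'$ is allowed. A nonempty finite set is \emph{unsplit} if it has no splitting.
\end{defn}

Singletons are unsplit, and so is the union of two intersecting unsplit sets. Given $Z\cu G$, lying in a common unsplit subset of $Z$ is thus an equivalence relation on $Z$. We call its classes the \emph{pieces} of $Z$.

If $F$ is unsplit and $(u|u')_v\leq r$ for some $u,u'\in F$, then $F\cup\{v\}$ is unsplit. This has two consequences:
\begin{enumerate}
\item[(P1)] points of $Z$ at distance at most $r$ lie in the same piece;
\item[(P2)] if $P$ is a piece of $Z$, then $Z\cap\hull(P)=P$.
\end{enumerate}

The next lemma is a discrete form of the fact that a continuum cannot be covered by sets whose diameters have small sum.

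\begin{lem}\label{avoid}
Let $F$ be unsplit, let $x\in\hull(F)$ and let $n\geq 0$ be an integer with $d(x,F)\geq n+r+\delta$. Suppose that $\mathcal{B}\cu G$ satisfies
\[\sum_{b\in\mathcal{B}}e^{-c|x-b|}<\frac{1}{8}.\]
Then there is a geodesic $\gamma$ of length $n$ that starts at $x$, avoids $\mathcal{B}$ and ends within $\delta$ of $\hull(F)$.
\end{lem}
\begin{proof}
Join $u,v\in F$ by an edge if $(u|v)_x\geq n$. We claim that this graph is connected. Otherwise, partition $F$ into two nonempty parts with no edges between them. If $u,u'$ lie in one part and $v$ in the other, then
\[(u|x)_v=|x-v|-(u|v)_x>r+\delta,\]
and likewise for $u'$. By \eqref{hyp1}, we get $(u|u')_v>r$. Thus the partition is a splitting, a contradiction.

Let $x$ lie on a geodesic between $z,z'\in F$, and let $z=z_0,...,z_k=z'$ be a path in the graph. Choose a geodesic from $x$ to $z_i$ and let $\gamma_i$ be its initial segment of length $n$. Since the triangle with vertices $x,z,z_i$ is $\delta$-slim, $\gamma_i$ lies within $\delta$ of $\hull(F)$.

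Suppose that each $\gamma_i$ contains a point $b_i\in\mathcal{B}$, and set $t_i:=|x-b_i|\leq n$. Then $(b_i|z_i)_x=t_i$. By \eqref{hyp1}, we have $(b_i|b_{i+1})_x\geq\min\{t_i,t_{i+1}\}-2\delta$, so
\[\rho_x(b_i,b_{i+1})\leq 2\left(e^{-ct_i}+e^{-ct_{i+1}}\right).\]
Erase loops from the sequence $b_0,...,b_k$, so that no point is repeated, and add $z$ and $z'$ at its two ends. Lemma~\ref{frink} applied to this chain yields
\[1=\rho_x(z,z')\leq 8\sum_{b\in\mathcal{B}}e^{-c|x-b|}<1,\]
a contradiction. So one of the $\gamma_i$ avoids $\mathcal{B}$.
\end{proof}

\subsection{Distance to a convex set.}

The following is the key step.

\begin{prop}\label{increase}
There is a constant $D_0$ with the following property. Let $\mf{h}\cu X$ be nonempty and convex, and set $f(g):=d(go,\mf{h})$. Let $F\cu G$ be unsplit and suppose that $x\in\hull(F)$ satisfies
\[f(x)\geq D_0,\qquad d(x,F)\geq\frac{f(x)}{2L}.\]
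Then there exists $y\in\hull(F)$ with $|x-y|\leq f(x)$ and $f(y)\geq f(x)+1$.
\end{prop}
\begin{proof}
Set
\[\phi:=f(x),\qquad n:=\lfloor\phi/4L\rfloor,\qquad s:=\lceil\sqrt n\,\rceil,\qquad\eps:=c/2C.\]
We assume $\phi$ to be large. All thresholds and implied constants below depend only on $r,\delta,\kappa,L,R,C$.

Pick $p\in\mf{h}$ with $d(xo,p)\leq\phi+1$, and let $\pi$ be the gate-projection to $I(xo,p)$. Define
\[\mathcal{B}:=\big\{g\in G\ \big|\ s\leq|x-g|\leq n,\ \diam\pi\big(B(go,\eps|x-g|)\big)\geq R\big\}.\]
By slimness with $t=\phi+1$, at most $(\phi+1)^Ce^{cj/2}$ elements of $\mathcal{B}$ lie at distance $j$ from $x$. Therefore
\[\sum_{b\in\mathcal{B}}e^{-c|x-b|}\leq(\phi+1)^C\sum_{j\geq s}e^{-cj/2}<\frac{1}{8}\]
for large $\phi$. We also have $d(x,F)\geq 2n\geq n+r+\delta$. Let $\gamma$ be the geodesic provided by Lemma~\ref{avoid}, and write $a_j:=\gamma(j)o$, so that $a_0=xo$. As $\gamma$ avoids $\mathcal{B}$,
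\begin{equation}\label{contract}
\diam\pi(B(a_j,\eps j))<R\qquad\text{for } s\leq j\leq n.
\end{equation}

We first show that the projection of $a_j$ barely moves. We have $d(a_0,\pi(a_s))\leq Ls$. Set $k:=\lfloor\eps s/L\rfloor$, which is positive for large $\phi$. If $s\leq j\leq j'\leq\min\{j+k,n\}$, then $a_{j'}\in B(a_j,\eps j)$, so $d(\pi(a_j),\pi(a_{j'}))<R$ by \eqref{contract}. Hence
\[\theta:=d(a_0,\pi(a_n))\leq Ls+R\lceil n/k\rceil=O(\sqrt n).\]

Now consider any $q\in\mf{h}$. The point $\pi(q)=m(a_0,p,q)$ lies in $I(p,q)\cu\mf{h}$, so $d(a_0,\pi(q))\geq\phi$. Thus
\[d(\pi(a_n),\pi(q))\geq\phi-\theta>R,\]
and \eqref{contract} forces $d(a_n,q)>\eps n$. Lemma~\ref{steps} provides $u\in I(a_n,q)$ with $\eps n-\kappa<d(a_n,u)\leq\eps n$. Using \eqref{contract} once more,
\begin{align*}
d(a_n,q)=d(a_n,u)+d(u,q)&\geq\eps n-\kappa+d(\pi(u),\pi(q))\\
&\geq\eps n-\kappa+\phi-\theta-R.
\end{align*}
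Since $q$ was arbitrary, $f(\gamma(n))\geq\phi+\eps n-O(\sqrt n)$. Finally, pick $y\in\hull(F)$ within $\delta$ of $\gamma(n)$. For large $\phi$, we have $|x-y|\leq n+\delta\leq\phi$ and $f(y)\geq f(\gamma(n))-L\delta\geq\phi+1$.
\end{proof}

\subsection{Quasiconvexity of pieces.}

Fix any integer $D>\max\{D_0,L\}$. For a wall $\mf{w}\in\W$ and $g\in G$, let $f_{\mf{w}}(g)$ be the distance from $go$ to the side of $\mf{w}$ that does not contain $go$. The function $f_{\mf{w}}$ is $L$-Lipschitz on $G$. We set
\[Z_{\mf{w}}:=\{g\in G\mid f_{\mf{w}}(g)<D\}.\]

\begin{thm}\label{pieces}
For every wall $\mf{w}$, every piece of $Z_{\mf{w}}$ is $2D^2$-quasiconvex.
\end{thm}
\begin{proof}
Let $P$ be a piece. Any two of its points lie in an unsplit set $F\cu P$. It thus suffices to show that, for such an $F$, every point of $\hull(F)$ is within $2D^2$ of $P$.

We first claim that $f_{\mf{w}}<2D$ on $\hull(F)$. Let $x$ maximise $f_{\mf{w}}$ on this finite set. If $f_{\mf{w}}(x)\geq 2D$, then
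\[d(x,F)\geq\frac{f_{\mf{w}}(x)-D}{L}\geq\frac{f_{\mf{w}}(x)}{2L}.\]
Apply Proposition~\ref{increase} to the side of $\mf{w}$ not containing $xo$. We obtain $y\in\hull(F)$ with $f_{\mf{w}}(y)\geq f_{\mf{w}}(x)+1$, contradicting maximality.

Now suppose that $x_0\in\hull(F)$ and $d(x_0,P)>2D^2$. By (P2), we have $x_0\not\in Z_{\mf{w}}$, i.e.\ $f_{\mf{w}}(x_0)\geq D$. We construct points $x_0,...,x_D\in\hull(F)$ with
\[f_{\mf{w}}(x_i)\geq D+i,\qquad|x_0-x_i|\leq 2Di.\]
Given $x_i$ with $i<D$, we have $d(x_i,F)\geq 2D>f_{\mf{w}}(x_i)$ by the claim. So Proposition~\ref{increase} applies and yields $x_{i+1}$. The point $x_D$ then contradicts the claim.
\end{proof}

\section{The cobounded action.}\label{new}

Let $G\curvearrowright X$ be as in Theorem~\ref{C}. We can assume that $X$ is countable and $\kappa$-connected for some $\kappa$. This already holds for the vertex set of a locally finite cube complex. In general, we replace $X$ with the subalgebra generated by $Go$ and use Lemma~\ref{steps}.

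Choose $r\geq 1$ at least as large as the length of every relator of $G$, and keep the notation of Section~\ref{max}.

\subsection{Cutting walls into pieces.}

Consider the $G$-set
\[\Om:=\{(\mf{w},P)\mid\mf{w}\in\W,\ P\text{ is a piece of }Z_{\mf{w}}\},\]
and its subsets $\Om_g:=\{(\mf{w},P)\in\Om\mid g\in P\}$. Forgetting $P$ identifies $\Om_g$ with
\[\W_g:=\{\mf{w}\mid g\in Z_{\mf{w}}\}=\bigcup_{d(go,u)<D}\W(go|u).\]
This is a countable union, so $\W_g$ is measurable. Its measure is finite by local finiteness, and it does not depend on $g$.

The image of $\Om_g\cap\Om_{g'}$ in $\W$ is also measurable: it is the union of the sets $\bigcap_{z\in F}\W_z$, as $F$ ranges over the countably many unsplit sets containing $g$ and $g'$. We declare $\Theta\cu\Om$ to be measurable if each $\Theta\cap\Om_g$ has measurable image in $\W$. The formula
\[\wh\mu(\Theta):=\int_{\W}\#\{P\mid(\mf{w},P)\in\Theta\}\,d\mu(\mf{w})\]
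defines a $G$-invariant measure on $\Om$, and $\wh\mu(\Om_g)=\mu(\W_1)<+\infty$.

Say that $\mf{w}$ \emph{cuts} an edge of the Cayley graph, with endpoints $x,y$, if it separates $xo$ from $yo$. Both endpoints then lie in $Z_{\mf{w}}$, since $D>L$, and they lie in the same piece by (P1). For $\omega=(\mf{w},P)$, let $E_{\omega}$ be the set of edges that are cut by $\mf{w}$ and have their endpoints in $P$.

\begin{lem}
Every loop in the Cayley graph crosses $E_{\omega}$ an even number of times.
\end{lem}
\begin{proof}
It suffices to consider a loop labelled by a relator. It crosses an even number of edges cut by $\mf{w}$. By (P1) and the choice of $r$, either all or none of these belong to $E_{\omega}$.
\end{proof}

We say that $\omega$ \emph{separates} $x,y\in G$ if paths from $x$ to $y$ cross $E_{\omega}$ an odd number of times. This partitions $G$ into two \emph{sides}, one possibly empty, and $E_{\omega}$ is the set of edges between them. Let $\s_g\cu\Om$ be the set of those $\omega$ that separate $1$ and $g$.

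\begin{lem}\label{bounds}
The set $\s_g$ is measurable and $d(o,go)\leq\wh\mu(\s_g)\leq L|g|$.
\end{lem}
\begin{proof}
For an edge with endpoints $x,y$, the set of $\omega$ separating $x$ and $y$ is the copy of $\W(xo|yo)$ in $\Om_x$. It has measure at most $L$. The set $\s_g$ is a symmetric difference of $|g|$ sets of this form, which gives measurability and the upper bound.

If $\mf{w}\in\W(o|go)$, then $\mf{w}$ cuts an odd number of edges of any path from $1$ to $g$. Hence $(\mf{w},P)\in\s_g$ for at least one piece $P$. This gives the lower bound.
\end{proof}

We have $\s_{gh}=\s_g\triangle g\s_h$. Thus $g\cdot\s:=g\s\triangle\s_g$ defines an isometric action on the median space of finite-measure subsets of $\Om$ (Example~\ref{sets}). The orbit of $\emptyset$ consists of the sets $\s_g$. Let $Y$ be the median subalgebra generated by this orbit. The action $G\curvearrowright Y$ is proper by Lemma~\ref{bounds}, and $Y$ is $L$-connected by Lemma~\ref{steps}.

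\subsection{Coboundedness.}

Set $k:=2D^2$ and
\[\Theta_g:=\bigcup_{|g-g'|\leq 2k+4\delta}\Om_{g'}.\]
The measure $N:=\wh\mu(\Theta_g)$ is finite and independent of $g$.

\begin{prop}\label{cobounded}
For every $y\in Y$, there exists $g\in G$ with $y\triangle\s_g\cu\Theta_g$, up to a null set. In particular, $d(y,\s_g)\leq N$.
\end{prop}
\begin{proof}
Represent $y$ as an iterated majority of sets $\s_x$, with $x$ in a finite set $T\cu G$. For $\omega=(\mf{w},P)\in\Om$, define
\[A_{\omega}:=\{x\in G\mid\omega\not\in y\triangle\s_x\},\qquad Q_{\omega}:=A_{\omega}\cup P.\]
The set $A_{\omega}$ is one of the two sides of $\omega$.

Any two sets $A_{\omega},A_{\omega'}$ share a point of $T$. This follows by induction on the expression for $y$: the majority of three sets agrees with one of the three at both $\omega$ and $\omega'$.

Moreover, $Q_{\omega}$ is $k$-quasiconvex. Indeed, consider a geodesic with endpoints in $Q_{\omega}$ and a maximal subpath of it outside $Q_{\omega}$. Every edge leaving $A_{\omega}$ has both endpoints in $P$. So the vertices immediately before and after this subpath lie in $P$, and Theorem~\ref{pieces} applies.

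By Lemma~\ref{helly}, some $g\in G$ lies within $2k+4\delta$ of every $Q_{\omega}$. If $\omega=(\mf{w},P)$ belongs to $y\triangle\s_g$, then $g\not\in A_{\omega}$. A shortest path from $g$ to $Q_{\omega}$ either ends in $P$ or crosses $E_{\omega}$. In both cases it meets $P$, so $\omega\in\Theta_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The action $G\curvearrowright Y$ is proper, and it is cobounded by Proposition~\ref{cobounded}. By repeated use of Lemma~\ref{steps}, points of $Y$ at distance $\rho$ are joined by a chain of at most $\rho+1$ steps, each of length at most $L+1$. The Milnor--\v{S}varc argument then shows that orbit maps are quasi-isometries.

If $d(\emptyset,y)\leq\rho$, the element $g$ in Proposition~\ref{cobounded} satisfies $\wh\mu(\s_g)\leq\rho+N$. It therefore lies in a finite set depending only on $\rho$. As $y\cu\s_g\cup\Theta_g$, all points of the ball $B(\emptyset,\rho)$ are subsets of one set of finite measure. By Example~\ref{sets}, $Y$ is locally finite.

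Suppose now that $X$ is the vertex set of a cube complex. Then $\wh\mu$ is the counting measure, and the previous paragraph shows that balls in $Y$ are finite. In particular, $Y$ is a median algebra with finite intervals. It is therefore the vertex set of a canonical ${\rm CAT}(0)$ cube complex, whose edges are the two-point intervals \cite{Roller,Chepoi}. These intervals have length at most $L$, as one sees by projecting a chain onto them. So the complex is locally finite. Vertex stabilisers are finite by properness, and there are finitely many orbits of vertices by coboundedness. Thus $G$ acts properly and cocompactly.
\end{proof}

\subsection{Applications.}

\begin{proof}[Proof of Theorem~\ref{A}]
The action is slim by Proposition~\ref{cubes slim}, so Theorem~\ref{C} provides a proper, cocompact action on a ${\rm CAT}(0)$ cube complex. By Theorem~1.1 in \cite{Agol}, a hyperbolic group with such an action is virtually compact special.
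\end{proof}

Recall that $K\leq G$ has \emph{finite height} if, for some $n$, every infinite subgroup of $G$ fixes at most $n$ points of $G/K$.

\begin{proof}[Proof of Theorem~\ref{B}]
There are finitely many orbits of hyperplanes, so there is $n$ such that every infinite subgroup stabilises at most $n$ hyperplanes. If a subgroup stabilises two hyperplanes, a finite-index subgroup of it stabilises each of the finitely many hyperplanes separating them. Hence the hypothesis of Theorem~\ref{A} holds with $R_0=n+1$. In particular, $G$ is cocompactly cubulated and the action is slim.

Let $K$ be the stabiliser of a hyperplane $\mf{w}$, and let $K_0\leq K$ be finitely generated. In Section~\ref{max}, take $r$ larger than the lengths of the generators of $K_0$, and then take $D>f_{\mf{w}}(1)$. We have $K\cu Z_{\mf{w}}$. By (P1), the subgroup $K_0$ lies in the piece $P$ that contains $1$. Since $K$ permutes the pieces of $Z_{\mf{w}}$, the stabiliser $K_1$ of $P$ in $K$ contains $K_0$.

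For $g\in P$, the hyperplane $g^{-1}\mf{w}$ belongs to the finite set $\W_1$. If $g,g'\in P$ give the same hyperplane, then $g'g^{-1}$ lies in $K$ and takes $g$ to $g'$, so it lies in $K_1$. Thus $K_1$ has finitely many orbits on $P$, and $K_1$ and $P$ are at finite Hausdorff distance. By Theorem~\ref{pieces}, $K_1$ is quasiconvex.

If $K$ is finitely generated, we can take $K_0=K$. Conversely, quasiconvex subgroups are finitely generated and have finite height \cite{GMRS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
The case $n=1$ is clear, so let $n\geq 2$. Endow the set of hyperplanes of $\HH^n$ with the invariant Radon measure for which the hyperplanes separating two points have measure equal to their distance. Let $X$ be the associated median space \cite{CDH}. Its points are represented by choices of one side for each hyperplane, such that a halfspace containing a chosen one is also chosen. The distance between two choices is the measure of the set on which they differ, and it is required to be finite from points of $\HH^n$.

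By \cite{CD}, the equivariant isometric embedding $\HH^n\hookrightarrow X$ has coarsely dense image. Hence $X$ is Gromov hyperbolic. Orbits of discrete subgroups of ${\rm Isom}(\HH^n)$ grow at most exponentially, so the action is slim by Proposition~\ref{hyp slim}.

It remains to check that $X$ is locally finite. Fix $o\in\HH^n$ and let $\psi(s)$ be the measure of the set of hyperplanes separating $o$ from a halfspace at distance $s$. As such halfspaces shrink to a boundary point, monotone convergence shows that $\psi(s)\to+\infty$. If a point of $X$ chooses a halfspace at distance $s$ from $o$, it lies at distance at least $\psi(s)$ from $o$. Therefore the points of any given ball in $X$ agree with $o$ on all hyperplanes missing a fixed compact subset of $\HH^n$. The remaining hyperplanes have finite measure, so $X$ is locally finite by Example~\ref{sets}. We conclude by Theorem~\ref{C}.
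\end{proof}

\end{document}
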